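\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{The Euclidean Algorithm Is Not Optimal among Its Peers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which computes $\gcd(a,b)$ from the remainder function and zero-tests alone, using $O(\log b/\log\log b)$ calls in the worst case.
This refutes the conjecture of van den Dries and Moschovakis \cite{DM04} that every such algorithm needs a logarithmic number of calls.
The algorithm is a master-slave machine in the style of Ng, Tavana and Yang \cite{NTY}, whose only slave takes remainders.
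The proof shows that such a machine can perform arithmetic on the differences between the numbers that it has computed.
The same bound holds for deciding coprimeness.
\end{abstract}

\maketitle

\section{Introduction}

This paper is motivated by a question about the cost of an algorithm relative to its primitive operations.
The Euclidean algorithm computes $\gcd(a,b)$ with $O(\log b)$ calls\footnote{Logarithms are to base $2$. We write $x\bmod y$ for the remainder of $x$ on division by $y$.} to the remainder function, and it does nothing else with its data except test them for zero.
Its \emph{peers} are all the algorithms with these primitives.
In 2004, van den Dries and Moschovakis proposed that no peer improves on it by more than a constant factor.
The statement later became the Main Conjecture of Moschovakis' book \cite{Mos}.

\begin{conj}[\cite{DM04,Mos}]\label{conj}
For every algorithm computing $\gcd$ from the remainder function there is an $r>0$ such that, on infinitely many pairs $a>b>1$, the algorithm makes more than $r\log a$ calls to that function.
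\end{conj}

Let us recall what is known.
Van den Dries and Moschovakis \cite{DM04} proved the lower bound $\frac1{10}\log\log a$, even for coprimeness and even if addition, subtraction and integer quotient are allowed.
Weaker bounds survive the addition of multiplication \cite{MST,DM09}.
In the other direction, Bshouty \cite{Bsh} computed the gcd in $O(\log a/\log\log a)$ steps from addition, subtraction, multiplication and division by constants, the floor operation and indirect addressing; see \cite{CG} for a parallel algorithm with the same bound.
Neither algorithm is a peer.
Pratt found a nondeterministic peer which needs only $O(\log\log a)$ calls on consecutive Fibonacci numbers (see \cite{Mos}), but this concerns one family of inputs.
We prove the following.

\begin{thm}\label{main}
There is a deterministic algorithm which computes $g=\gcd(a,b)$, for all $a,b\geq1$, with $O(n/\log n)$ calls to the remainder function and zero-tests, where $n=2+\log(b/g)$.
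It has no other access to $a$ and $b$.
Consequently Conjecture \ref{conj} is false.
\end{thm}

Our starting point is the analysis of algorithms by Ng, Tavana and Yang \cite{NTY}.
They separate a discrete \emph{master}, which organizes the computation, from the \emph{slaves}, which operate on the data, and they let information return to the master only through zero-tests.
A computation is then a branch of a binary tree, along which every datum is a fixed composition of primitives applied to the input.
This tells us what a counterexample must look like.
Its master learns only $o(n)$ bits, so it cannot read the digits of the input and look them up in a table.
The look-up must be done by a fixed composition of remainders, without the master learning the result.

The obstacle is that a remainder never exceeds its arguments, so a peer can neither add nor multiply.
We therefore store a small number $\sigma$ as the difference of two large computed numbers $h+\sigma$ and $h$.
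The identity
\[
X\bmod h-X\bmod(h+\sigma)=\lfloor X/h\rfloor\,\sigma,
\]
valid whenever the two quotients agree, multiplies $\sigma$ although all computed numbers decrease.
In Section \ref{sec:arith} we develop this into a fast gcd algorithm, which needs a configuration of bounded size, called a seed, to start.
In Section \ref{sec:seed} we show how to find a seed on an arbitrary input.

Three devices in Section \ref{sec:arith} are borrowed.
Performing many Euclidean steps at once from leading digits is due to Lehmer \cite{Leh}.
Coding a table by the Chinese Remainder Theorem is G\"odel's \cite{God}.
Expanding a quotient with divisor $V-x$ as a geometric series comes from Bshouty's method of polynomial evaluation, described in \cite{LZ}.

\section{Computation from the Remainder Function}\label{sec:arith}

\subsection{Formalizing the peers by master-slave machines}

\begin{defi}
A \emph{remainder machine} consists of a Turing machine, called the master, and a sequence of registers containing natural numbers.
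At the start two registers contain $a$ and $b$.
The master cannot read the registers. It can name registers in two kinds of commands:
\begin{enumerate}
\item a \emph{call}, which puts $x\bmod y$ into a new register, where $x$ and $y$ are the contents of two registers (we let $x\bmod0=x$);
\item a \emph{zero-test}, which tells the master whether a register contains $0$.
\end{enumerate}
The master halts by naming the output register.
A number is \emph{known} once it is in a register.
\end{defi}

No register needs to be tested twice, so we count only calls.
Since $\lambda x\bmod\lambda y=\lambda(x\bmod y)$, the inputs $(a,b)$ and $(a/g,b/g)$ follow the same branch of the computation tree, and their registers differ by the factor $g$.
In particular, every known number is a multiple of $g$.

Known numbers can be compared with $O(1)$ calls.
Indeed, for $x,y>0$ and $r=x\bmod y$, we have $x<y$ if and only if $r\ne0$ and $r\bmod x=0$.
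Hence congruences between known numbers, to a known modulus, can be tested too.
Call a finite set of positive numbers \emph{narrow} if its maximum is less than twice its minimum.
If $x\geq y$ belong to a narrow set, then $x\bmod y=x-y$.

\begin{defi}
Let $J,K$ be positive integers with $2J\le K$.
A \emph{seed} with unit $\gamma\geq1$ consists of the numbers $j\gamma$ for $1\le j\le K$, together with three integers $u_1,u_2,u_3\in[J\gamma,(J+1)\gamma)$.
\end{defi}

\begin{thm}\label{fromseed}
There are constants $J,K$ with the following property.
Given registers containing a seed with $\gamma\le2^n$, where $n\geq2$, a remainder machine can compute $\gcd(\gamma,u_1,u_2,u_3)$ with $O(n/\log n)$ calls.
\end{thm}

The rest of this section proves Theorem \ref{fromseed}.

\subsection{Arithmetic on differences}

The computation is divided into epochs $i=i_0,i_0+1,\dots$, where $i_0$ is a sufficiently large constant.
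Constants implied by $O(\cdot)$ in the description of an epoch do not depend on $i$ or $i_0$.
Epoch $i$ has a unit $\gamma$, which is a positive integer, and the parameters
\[
R=2^i,\qquad S=R^{10},\qquad V=2^{S^2},\qquad w=S^4,\qquad m=S^{10}.
\]

We shall use five \emph{tables}, each a function of two integers $0\le k,l<R^5$.
The first is $\lfloor k/l\rfloor$, for $l>0$.
The other four give, for $k>0$ and $l\le k$, integers $p,q,p',q'\in[0,R]$ such that
\begin{equation}\label{dirichlet}
|ql-pk|\le k/R,\qquad |qp'-pq'|=1.
\end{equation}
Coprime $p\le q\le R$ satisfying the inequality exist by Dirichlet's approximation theorem, and $p',q'$ come from B\'ezout's identity.
Unspecified values are $0$.

Choose $0\le\kappa<S!$ with $V+\kappa\equiv1\pmod{S!}$, and put $M_j=V+\kappa+jS!$ for $0\le j<S$.
These numbers lie in $[V,9V/8]$.
They are pairwise coprime, because a prime dividing two of them would divide $S!$.
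Let $\Pi$ be their product.
For each table $f$, let $T_f\in[\Pi,2\Pi)$ satisfy
\[
T_f\bmod M_{kR^5+l}=f(k,l)\qquad(0\le k,l<R^5).
\]
Let $\mathcal T$ consist of $RV$, $V^2$ and the five numbers $T_f$.
Its members lie in $[V,2^{2S^3}]$.
They depend only on $i$, so the master can compute their binary expansions by itself.

\begin{defi}
Put $h_t=2^{w+6t}\gamma$ for $0\le t\le m$.
The \emph{scaffold} of the epoch consists of the following $O(m)$ positive multiples of $\gamma$, for $0\le t\le m$:
\begin{enumerate}
\item $jh_t$ for $1\le j\le128$;
\item $X$ and $X\pm h_t/4$, where $X=Th_t/V$ with $T\in\mathcal T$, or $X=h_{t-2}h_t/(V\gamma)$ with $t\geq2$.
\end{enumerate}
An integer $\sigma$ is \emph{held at level $t$} if $h_t+\sigma$ is known.
\end{defi}

By a \emph{program} we mean a computation, directed by the master, on integers of absolute value at most $2^{w/2}\gamma$.
Its instructions are subtraction, testing a sign, \emph{exporting} a nonnegative number (making it known), and
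\[
\Div_T(\tau,\sigma)=\left\lfloor\frac{T}{V+\tau/\gamma}\right\rfloor\sigma
\qquad(T\in\mathcal T,\ |\tau|\le V\gamma/8).
\]
Zero and addition are obtained from subtraction.
The inputs have \emph{depth} $0$, and the depth of a result is one more than the greatest depth of its operands.
Sign tests and exports do not contribute to depth.

\begin{lem}\label{simulate}
Suppose that the scaffold is known and that the inputs of a program are held at level $m$.
If all depths are at most $m/3$, then a remainder machine can run the program with $O(1)$ calls per instruction.
\end{lem}

\begin{proof}
We first describe three operations, each costing $O(1)$ calls.

(a) If $\sigma$ is held at level $t$, $s<t$ and $|\sigma|\le h_s/2$, then we can hold $\sigma$ at level $s$.
Indeed, $h_t/h_s\equiv1\pmod{63}$, so $(h_t+\sigma)\bmod63h_s=h_s+\sigma$.

(b) Let $h=h_{t-1}$.
If $x,y$ are known, $8h\le y\le128h$ and $|x-y|\le h/2$, then we can hold $x-y$ at level $t-1$.
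Find $j=\lfloor y/h\rfloor$ by comparisons, and compute
\begin{align*}
y'&=y\bmod(j-2)h=y-(j-2)h\in[2h,3h),\\
x'&=x\bmod(j-3)h=x-(j-3)h\in[5h/2,9h/2).
\end{align*}
Then $x'\bmod y'=h+x-y$.

(c) Suppose that $D\in[7h_t/8,9h_t/8]$, and that $D$, $D-\sigma$, $X$ and $X\pm h_t/4$ are known.
Let $q=\lfloor X/D\rfloor$ and assume $(q+1)|\sigma|\le h_{t-1}/2$.
Then we can hold $q\sigma$ and $-q\sigma$ at level $t-1$.
To see this, let $X'=X+h_t/4$ if $X\bmod D<h_t/2$, and $X'=X-h_t/4$ otherwise.
In both cases
\[
y:=X'\bmod D=X'-qD\in[h_t/4,\,D-h_t/8].
\]
It follows that $x:=X'\bmod(D-\sigma)=y+q\sigma$.
Now apply (b) to $x$ and $y$, in either order.

We hold each number of depth $d$ at level $m-3d$, using (a) to adjust levels.
A sign test compares $h_t+\sigma$ with $h_t$, and an export is the call $(h_t+\sigma)\bmod h_t$.
Subtraction is (b), applied to $h_t+\sigma$ and $h_t+\tau$.

Finally, suppose that the operands of $\Div_T(\tau,\sigma)$ are held at level $t\geq3$.
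Let $\tau'=h_{t-2}\tau/(V\gamma)$, so that $|\tau'|\le h_{t-2}/8$.
Apply (c) to $-\tau$, with $D=h_t$ and $X=h_{t-2}h_t/(V\gamma)$, to hold $\tau'$ at level $t-1$.
By (a) and (b), hold $\tau'$ and $\tau'-\sigma$ at level $t-2$.
Thus $D=h_{t-2}+\tau'$ and $D-\sigma$ are known.
For $X=Th_{t-2}/V$ we have $X/D=T/(V+\tau/\gamma)\le T$, and $(T+1)|\sigma|\le h_0/2$.
So (c) holds the required result at level $t-3$.
\end{proof}

Observe that the master never learns the quotient $q$ in (c).
This is what makes the next lemma possible.

\begin{lem}\label{lookup}
After a preparation of $O(w)$ instructions starting from $\gamma$, a program can compute each of
\[
R\sigma\qquad\text{and}\qquad f(\lfloor\tau/\gamma\rfloor,\lfloor\tau'/\gamma\rfloor)\,\sigma
\]
with $O(1)$ instructions, whenever $f$ is a table, $0\le\tau,\tau'<R^5\gamma$ and $|\sigma|\le V\gamma$.
\end{lem}

\begin{proof}
The preparation computes $c\gamma$ for $c=R^5,S!,\kappa,V,T_f$ by doubling and adding.
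We have $R\sigma=\Div_{RV}(0,\sigma)$.

Next let $x=\tau/\gamma\in[0,S]$. Then
\[
\Div_{V^2}(-\tau,\sigma)-\Div_{V^2}(0,\sigma)=\left\lfloor x+\frac{x^2}{V-x}\right\rfloor\sigma.
\]
The coefficient is $\lfloor x\rfloor$ or $\lfloor x\rfloor+1$.
We find out which by taking $\sigma=\gamma$ and comparing the result with $\tau$.
Hence we can multiply any $\sigma$ with $|\sigma|\le V\gamma$ by $\lfloor\tau/\gamma\rfloor$.

Now let $k=\lfloor\tau/\gamma\rfloor$, $l=\lfloor\tau'/\gamma\rfloor$ and $j=kR^5+l$.
With the multiplication just obtained, compute $j\gamma$ and then $\tau^*=(\kappa+jS!)\gamma$.
Since $V\gamma+\tau^*=M_j\gamma$,
\[
T_f\gamma-\Div_{T_f}(\tau^*,V\gamma+\tau^*)=f(k,l)\gamma.
\]
One more multiplication gives $f(k,l)\sigma$.
All numbers used have absolute value at most $2^{3S^3}\gamma\le2^{w/2}\gamma$.
\end{proof}

\subsection{Accelerating the Euclidean algorithm}

\begin{lem}\label{lehmer}
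Let $0\le\alpha,\beta\le\gamma$ and $\ell\geq1$.
After the preparation, a program of $O(\ell)$ instructions computes $\alpha',\beta'\in[0,R\gamma]$ with $\gcd(\alpha',\beta')=\gcd(\alpha,\beta)$ and $\beta'\le R^{-\ell}\gamma$.
\end{lem}

\begin{proof}
We may assume $\alpha\geq\beta>0$.
Along with $\alpha,\beta$ we keep $A\alpha,A\beta$, where $A$ is a power of $R$, initially $1$.
To \emph{normalize} a number $\xi$ with $0<A\xi\le R^3\gamma$ is to multiply $A\xi$ by $R$ until it lies in $(R^2\gamma,R^3\gamma]$.
If the total factor multiplying $\xi$ ever reaches $R^{\ell+3}$, then $\xi\le R^{-\ell}\gamma$, and we stop with the current pair.
We also stop if a member of the pair becomes $0$.
First normalize $\alpha$, updating $A$ and $A\beta$. Then repeat the following two steps.

Step 1. Let $k=\lfloor A\alpha/\gamma\rfloor\geq R^2$ and $l=\lfloor A\beta/\gamma\rfloor$.
With the coefficients from \eqref{dirichlet}, compute
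\[
\alpha^*=|q'\beta-p'\alpha|,\qquad\beta^*=|q\beta-p\alpha|,
\]
and in the same way $A\alpha^*$ and $A\beta^*$.
This takes $O(1)$ instructions and preserves the gcd.
We have $\alpha^*\le R\alpha$.
Also $A\beta^*/\gamma\le k/R+R\le2k/R$, so $\beta^*\le2\alpha/R$.

Step 2. Normalize $\beta^*$, obtaining $y=R^eA\beta^*$, and perform long division:
\[
x_0=A\alpha^*,\qquad d_j=\lfloor x_j/y\rfloor,\qquad x_{j+1}=R(x_j-d_jy).
\]
Here $x_j\le R^4\gamma$ and $y>R^2\gamma$, so $x_j/y$ differs from $\lfloor x_j/\gamma\rfloor/\lfloor y/\gamma\rfloor$ by at most $1$.
Thus the first table gives $d_j$ with an error of at most $1$, which sign tests detect.
So we can multiply by $d_j$ with $O(1)$ instructions.
Now $Q=\lfloor\alpha^*/\beta^*\rfloor$ equals $\sum_{j\le e}d_jR^{e-j}$, and Horner's rule gives $Q\beta^*$.
Replace $(\alpha,\beta)$ by $(\beta^*,\alpha^*-Q\beta^*)$, and $A$ by $R^eA$.
The new values of $A\alpha$ and $A\beta$ are $y$ and $x_e-d_ey$.
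This step takes $O(e+1)$ instructions.

Each repetition divides $\alpha$ by at least $R/2\geq\sqrt R$, and each starts with $\alpha>R^2\gamma/A>R^{-\ell-1}\gamma$.
So there are $O(\ell)$ repetitions.
The exponents $e$ add up to at most $\ell+3$.
\end{proof}

\subsection{Renewing the scaffold}

A scaffold supports only depth $m/3$.
But within that depth Lemma \ref{lehmer} removes $\Omega(m\log R)$ bits, which leaves room for a larger scaffold underneath.
We say that an epoch is \emph{ready} if its scaffold is known, and $\gamma$ and three integers $\beta_1,\beta_2,\beta_3\in[0,\gamma)$ are held at level $m$.
The gcd of the epoch is the gcd of these four numbers.

\begin{lem}\label{renew}
There is a constant $\varepsilon>0$ such that the following holds for large $i$.
If epoch $i$ is ready, then with $O(m)$ calls we can either compute its gcd, or make epoch $i+1$ ready with the same gcd and with a unit $\gamma'\le R^{-\lfloor\varepsilon m\rfloor}\gamma$.
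\end{lem}

\begin{proof}
Carry out the preparation and let $\ell=\lfloor\varepsilon m\rfloor$.
Apply Lemma \ref{lehmer} to $(\gamma,\beta_1)$.
If it returns $\beta'=0$, then $\alpha'\le\gamma$, and we apply it to $(\alpha',\beta_2)$; similarly for $\beta_3$.
Choose $\varepsilon$ so that these applications take at most $m/6$ instructions.
If all three return $\beta'=0$, export the gcd.
Otherwise we obtain $0<\gamma'\le R^{-\ell}\gamma$ and $z_1,z_2,z_3\in[0,R\gamma]$ which together have the gcd of the epoch.

The parameters $w,m$ of epoch $i+1$ are constant multiples of the present ones.
Hence every member of the new scaffold has the form
\[
(c2^e+c'2^{e'})\gamma',\qquad c'\in\{-1,0,1\},\quad0\le e,e'\le O(m),
\]
where $c$ ranges over a bounded number of integers with $O(w)$ bits, among them $1$.
As $\gamma'\le2^{-i\ell}\gamma$, all such numbers have absolute value at most $\gamma$ when $i$ is large.
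Compute each $c\gamma'$ by doubling and adding.
Then compute the numbers $cR^j\gamma'$ by repeated multiplication by $R$, and fill in the other $c2^e\gamma'$ by fewer than $i$ doublings from each of them.
This takes $O(m)$ instructions and adds only $O(w+m/i)$ to the depth.
Form and export the new scaffold, the numbers $2^e\gamma'$, and $h'+\gamma'$, where $h'=2^E\gamma'$ is the largest of the new numbers $h_t$.

It remains to hold $z\bmod\gamma'$ at the new top level, for $z=z_1,z_2,z_3$.
Export $z$ and let $Q=\lfloor z/\gamma'\rfloor$.
Bit $e$ of $Q$ is $1$ exactly when $z\bmod2^{e+1}\gamma'\geq2^e\gamma'$.
So with $O(m)$ calls the master learns the number $0\le k<2^{E+1}$ with $Q+k\equiv2^E\pmod{2^{E+1}}$.
Compute $z+k\gamma'$, adding the appropriate numbers $2^e\gamma'$ in a balanced tree, and export it. Then
\[
(z+k\gamma')\bmod2h'=h'+(z\bmod\gamma').
\]

The whole program has $O(m)$ instructions.
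Its depth is at most $m/6+O(w+m/i)$, which is at most $m/3$ for large $i$.
So Lemma \ref{simulate} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fromseed}]
Let $J=h_m/\gamma$ in epoch $i_0$, and let $K$ be so large that the scaffold of that epoch lies below $K\gamma$.
A seed then makes epoch $i_0$ ready, with $\beta_s=u_s-J\gamma$.
Apply Lemma \ref{renew} repeatedly.
Units are positive integers, so in any epoch other than the last we have $i\lfloor\varepsilon m\rfloor\le n$.
As $\log m=100i$, this gives $m=O(n/\log n)$.
The values of $m$ form a geometric progression, so their sum over all epochs is also $O(n/\log n)$.
\end{proof}

\section{Finding a Seed}\label{sec:seed}

Fix $J,K$ as in Theorem \ref{fromseed}.
There are two difficulties.
We have to show that a seed occurs among a small family of computable numbers, and the master has to recognize it without being able to test an equation such as $x=2y$.

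\subsection{Seeds from narrow sets}

Let $Y$ be a finite set of positive integers whose members carry distinct integer \emph{indices}.
Let $\cl_C(Y)$ be the set of values of terms of depth at most $C$ built from members of $Y$ by the operation $\bmod$.
It has at most $(|Y|+1)^{2^C}$ elements.

\begin{defi}\label{candidate}
A \emph{candidate} over $Y$ consists of members $y_1>y_2>y_3$ of $Y$, the index of $y_2$ lying between the other two indices, and of natural numbers $x_j>0$ for $1\le j\le K$, and $u_s$, $z_{s,j}$ for $1\le s\le3$, $0\le j\le3K$, such that:
\begin{enumerate}
\item[(C1)] $x_1$ divides every $x_j$, $\ x_J\le u_s<x_{J+1}$, and $z_{s,j}\equiv u_s\pmod{x_1}$;
\item[(C2)] $z_{s,k}>0$ and $z_{s,j}\bmod z_{s,k}=x_{j-k}$ whenever $2K\le k<j\le3K$;
\item[(C3)] $z_{s,0}=y_1\bmod y_s>0$ and $y_1\equiv y_s\pmod{z_{s,0}}$ for $s=2,3$;
\item[(C4)] $y_1\equiv z_{1,j}\pmod{z_{2,0}}$ for some $j$.
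\end{enumerate}
\end{defi}

These conditions can be tested with $O(1)$ calls.
They are meant to certify that the $x_j$ and $u_s$ form a seed.
We shall see in Lemma \ref{round} when they really do.

\begin{prop}\label{narrow}
There is a constant $C$ such that, if $n\geq2$, $Y\subseteq[1,2^n]$ is narrow and $|Y|\geq C\log n$, then $\cl_C(Y)$ contains a candidate over $Y$.
\end{prop}

We need two lemmas.
A strictly monotone sequence $p_1,\dots,p_k$ is \emph{lacunary} if the distances $\delta_i=|p_i-p_k|$ satisfy $\delta_{i+1}\le\delta_i/10$.
Subsequences and nonconstant affine images of lacunary sequences are lacunary.
Put $\mu=K+7$.

\begin{lem}\label{sumset}
Let $P=\{p_1,\dots,p_\mu\}$ be a lacunary sequence and $E$ a finite set with $2^\mu\diam E\le|p_{\mu-1}-p_\mu|/10$.
If $Z=t+P+E$ is a narrow set of integers, then $\cl_\mu(Z)$ contains every positive sum of at most $2^{\mu-1}$ elements of $E-E$.
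\end{lem}

\begin{proof}
Let $E_i$ be the set of sums of $2^i$ elements of $E-E$, so that $E_i-E_i=E_{i+1}$.
With $\delta_i=|p_i-p_\mu|$, put
\[
F_i=\{\delta_i-\delta_j+e: i<j\le\mu,\ e\in E_{i-1}\}\qquad(1\le i<\mu).
\]
Then $F_i\subseteq[0.8\delta_i,1.1\delta_i]$, so $F_i$ is narrow.
Moreover $F_1\subseteq Z-Z$, $F_{i+1}\subseteq F_i-F_i$ and $E_{\mu-1}=F_{\mu-1}-F_{\mu-1}$.
A positive difference of members of a narrow set is a remainder, and the lemma follows.
\end{proof}

\begin{lem}\label{dichotomy}
There is a constant $c>0$ such that every sufficiently large finite set $Y$ of reals contains one of the following:
\begin{enumerate}
\item[(I)] two lacunary sequences of length $3\mu$, whose distance from each other is at least ten times the diameter of either;
\item[(II)] a lacunary sequence of length at least $c|Y|$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $Y_0\supseteq\dots\supseteq Y_t$ have at least two points each and $\diam Y_{j+1}\le\frac14\diam Y_j$.
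Choose $p\in Y_t$ and $p_j\in Y_{3j}$ with $|p_j-p|\geq\frac12\diam Y_{3j}$.
Then $|p_{j+1}-p|\le|p_j-p|/32$.
Keeping the $p_j$ on one side of $p$, we get a lacunary sequence of length at least $t/6$.

Divide the convex hull of a finite set into $100$ equal intervals, and let $I$ be one containing the most points.
Passing to $I$ repeatedly, we see that there is an $M$ such that any $M$ points contain a lacunary sequence of length $3\mu$.

Now suppose that (I) fails, and divide a subset of $Y$ with at least $100M$ points in this way.
An interval separated from $I$ by ten or more others contains fewer than $M$ points.
So after deleting at most $100M$ points, the rest lie in $21$ consecutive intervals.
This can be repeated at least $|Y|/(100M)-1$ times, and the first paragraph gives (II).
\end{proof}

\begin{proof}[Proof of Proposition \ref{narrow}]
\textbf{Claim.} There is a lacunary sequence $Y^*\subseteq Y$ of length $\mu$ such that $\cl_{\mu+3}(Y)$ contains every positive sum of at most $2^{\mu-1}$ elements of $Y^*-Y^*$.

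\smallskip\noindent
\textbf{Proof of Claim.} Apply Lemma \ref{dichotomy}.

Case (I). Let $\delta_i$ and $\delta_i'$ be the distances to the last term in the two sequences, and assume $\delta_\mu\geq\delta'_\mu$.
Let $P$ consist of the first $\mu$ terms of the first sequence, and $Y^*$ of the last $\mu$ terms of the second.
The last gap of $P$ is at least $9\delta_\mu$, and $\diam Y^*\le10^{-\mu-1}\delta_\mu$.
One of $P-Y^*$ and $Y^*-P$ is a narrow subset of $\cl_1(Y)$, and Lemma \ref{sumset} applies to it.

Case (II). Let $\delta_1>\dots>\delta_k=0$ be the distances to the last term.
All positive differences of these numbers lie in $\cl_1(Y)$.
Put $j=k-3\mu+1$, $P=\{\delta_j,\dots,\delta_{j+\mu-1}\}$ and $E=\{\delta_{k-\mu+1},\dots,\delta_k\}$.
Let $Y^*$ consist of the last $\mu$ terms of the sequence, so that $E-E=Y^*-Y^*$.
As in Case (I), $P$ and $E$ satisfy the inequality of Lemma \ref{sumset}.

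There is an $i\le j-5$ such that $\xi=\delta_i$, $\eta=\delta_{i+1}$ and $\zeta=\delta_{i+2}$ satisfy
\[
100\,\delta_j\,\xi/\eta\le\zeta.
\]
Otherwise the numbers $\lambda_i=\log_{10}(\delta_i/\delta_j)-2$ satisfy $\lambda_i>\lambda_{i+1}+\lambda_{i+2}$ for $i\le j-5$, and $\lambda_{j-4},\lambda_{j-3}\geq1$.
Then $\lambda_1$ is exponentially large in $j$, which contradicts $\lambda_1\le n$ if $C$ is large.

Write $\xi=q\eta+\omega$ with $|\omega|\le\eta/2$.
Then $10\le q\le2\xi/\eta$, so $qp\le\zeta/50$ and $e\le\zeta/50$ for all $p\in P$ and $e\in E$.
If $|\omega|\geq\zeta/2$, let $q'=\lfloor\xi/\eta\rfloor\le q$ and $\omega'=\xi-q'\eta\in[\zeta/2,\eta-\zeta/2]$. Then
\[
(\xi-e)\bmod(\eta-p)=\omega'+q'p-e.
\]
If $|\omega|<\zeta/2$, let $\theta=\zeta-\omega\in(\zeta/2,3\zeta/2)$. Then
\begin{align*}
(\xi-\zeta)\bmod(\eta-p)&=\eta-\theta+(q-1)p,\\
(\eta-e)\bmod\bigl(\eta-\theta+(q-1)p\bigr)&=\theta-(q-1)p-e.
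\end{align*}
So $\omega'+q'P-E$ or $\theta-(q-1)P-E$, respectively, is a narrow subset of $\cl_3(Y)$.
Lemma \ref{sumset} now proves the Claim.

\smallskip
By the Erd\H{o}s--Szekeres theorem, three of the first five terms of $Y^*$ have monotone indices.
Call them $y_1>y_2>y_3$.
Let $\delta=y_1-y_2$, and let $\gamma$ be the last gap of $Y^*$.
By lacunarity, $10K\gamma\le\delta$.
The Claim supplies $x_j=j\gamma$ for $1\le j\le K$, as well as
\[
2\delta,\qquad\delta\pm j\gamma,\qquad z_{s,j}=y_1-y_s+j\gamma\qquad(s=2,3;\ 0\le j\le3K).
\]
One of $y_1\bmod2\delta$ and $y_2\bmod2\delta$ lies in $[\delta,2\delta)$. Call it $z$; then $z\equiv y_1\pmod\delta$.
For $0\le j\le3K$ we have
\begin{align*}
z\bmod(\delta-j\gamma)&=z-\delta+j\gamma&&\text{if }z<1.3\delta,\\
z\bmod(\delta+j\gamma)&=z-\delta-j\gamma&&\text{if }z\geq1.3\delta.
\end{align*}
In either case we get a progression with difference $\gamma$ containing $z-\delta$.
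Let $z_{1,0},\dots,z_{1,3K}$ list it in increasing order.
Finally let $u_s=z_{s,j}\bmod2J\gamma$, with $j<2J$ chosen so that $u_s\in[J\gamma,(J+1)\gamma)$.
Then (C1)--(C4) hold, and all terms used have bounded depth.
\end{proof}

\subsection{Residues of the Euclidean sequence}

For the rest of this section assume $\gcd(a,b)=1$.
Let $r_0=b$, $r_1=a\bmod b$ and $r_{i-1}=q_ir_i+r_{i+1}$ be the Euclidean sequence.
Consecutive terms are coprime, and $r_i\geq2r_{i+2}$.
Define the continuants $d_{ij}$, for $i\le j$, by
\[
d_{ii}=0,\qquad d_{i,i+1}=1,\qquad d_{i,j+1}=q_jd_{ij}+d_{i,j-1}.
\]
The following standard identities, for $i<j<k$, follow by induction:
\begin{gather}
r_i=d_{i,j+1}r_j+d_{ij}r_{j+1},\qquad d_{i-1,j}=q_id_{ij}+d_{i+1,j},\label{expand}\\
d_{ik}d_{j,k+1}-d_{jk}d_{i,k+1}=\pm d_{ij},\qquad d_{ik}r_j-d_{jk}r_i=\pm d_{ij}r_k.\label{det}
\end{gather}
They show that $\gcd(r_i,r_j)$ divides $d_{ij}$, and that
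\begin{equation}\label{growth}
2^{(j-i-2)/2}\le d_{ij}\le r_i/r_{j-1}.
\end{equation}
The recurrences also show that $d_{ij}$ does not decrease when $j$ is increased or $i$ is decreased, and that it grows by a factor of at least $5$ in four such steps.

Let $H\geq2$.
We call a stretch $r_e,\dots,r_{e+N+1}$ of positive terms \emph{good} if $r_e\le Hr_{e+N+1}$.
In the next two lemmas all indices belong to one good stretch, so $d_{ij}\le H$.
We fix a modulus $v\geq1$ and write $c_i=r_i\bmod v$.

\begin{lem}\label{three}
Suppose that $j-i\geq4$, $k-j\geq4$, the residues $c_i,c_j,c_k$ are positive, and $c_i+c_k<5c_j$.
Then $\gcd(c_i,c_j,c_k)\le2H^2$.
\end{lem}

\begin{proof}
By \eqref{det}, $d_{ik}c_j-d_{jk}c_i\mp d_{ij}c_k=sv$ for some integer $s\le2H$.
Since $d_{ik}\geq5d_{jk}$ and $d_{ik}\geq5d_{ij}$, we have $s>0$.
The gcd divides $sv$, $sc_i$ and $sc_j$.
Hence it divides $sr_i$ and $sr_j$, and therefore $sd_{ij}$.
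\end{proof}

The master cannot measure the ratio of a residue to $v$ directly.
The following test, which costs $O(1)$ calls, compares it with a ratio in the Euclidean sequence.
We say that a pair $i<j$ \emph{passes} if
\[
c_j=0\qquad\text{or}\qquad(r_i\bmod r_j)\bmod v=c_i\bmod c_j.
\]

\begin{lem}\label{ruler}
\begin{enumerate}
\item[(a)] If $v>H^2$ and both $(i,j)$ and $(i,j+1)$ pass, then one of $c_j,c_{j+1}$ is positive and less than $v/\lfloor r_i/r_j\rfloor$.
\item[(b)] If $(i,j)$ does not pass, $k>j$ and $d_{jk}>d_{ij}$, then $\max(c_k,c_{k+1})\geq vr_{k+1}/r_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $l\in\{j,j+1\}$ and $Q=\lfloor r_i/r_l\rfloor\le H$.
If $c_l>0$, put $Q'=\lfloor c_i/c_l\rfloor$; passing gives $v\mid(Q-Q')r_l$.
If $Q'\geq Q$, then $c_l<v/Q$ and we are done.
In all other cases, including $c_l=0$, we have $v\mid\lambda_lr_l$ for some $1\le\lambda_l\le H$.
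If this held for both values of $l$, then $v$ would divide $\lambda_j\lambda_{j+1}\le H^2$, which is impossible.

(b) Suppose that $c_k,c_{k+1}<vr_{k+1}/r_i$.
For $l=i,j$ we have $d_{l,k+1}+d_{lk}\le r_i/r_{k+1}$ by \eqref{expand}.
So $d_{l,k+1}c_k+d_{lk}c_{k+1}$ is less than $v$, and therefore equals $c_l$.
As $c_j\ne0$, both $c_i/c_j$ and $r_i/r_j$ lie in the closed interval with endpoints $d_{i,k+1}/d_{j,k+1}$ and $d_{ik}/d_{jk}$.
By \eqref{det} its length is $d_{ij}/(d_{jk}d_{j,k+1})$, which is positive and less than both $1/d_{jk}$ and $1/d_{j,k+1}$.
An integer in this interval would have to equal both endpoints, so there is none.
Thus the two ratios have the same integer part $Q$.
Then $c_i\bmod c_j=c_i-Qc_j$ lies in $[0,v)$ and is congruent to $r_i-Qr_j$ modulo $v$.
So $(i,j)$ passes, a contradiction.
\end{proof}

\subsection{The search}

Let $B$ be a sufficiently large power of $2$, and put
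\[
n=B^8,\qquad N=B^7,\qquad L=B^4,\qquad H=2^{n/2000}.
\]
A \emph{round} starts from a known stretch $r_e,\dots,r_{e+N+1}$ and a known number $1\le v_0\le2^n$.
Let $i_s=e+sL$.
For $0\le s<B^3$, we say that \emph{window $s$ passes} if both $(i_s,i_{s+1})$ and $(i_s,i_{s+1}+1)$ pass.
Let $C$ be the constant of Proposition \ref{narrow}.
The round proceeds as follows, and is abandoned if some step cannot be carried out.

Step 1. Set $v=v_0$ and repeat the following at most $2B^4$ times.
Test all windows with modulus $v$.
If none passes, go to Step 2.
Otherwise choose a passing window $s$, and replace $v$ by the least positive number among $c_j,c_{j+1}$, where $j=i_{s+1}$.

Step 2. For each $k\equiv e\pmod8$ with $e\le k<e+N$, select the larger of $c_k,c_{k+1}$, together with its index.
Sort the selected residues, keep the largest $N/32$, and delete repetitions of values.
A \emph{block} is a set of $\lceil C\log n\rceil$ consecutive members of the resulting list.

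Step 3. For each block $Y$, compute $\cl_C(Y)$ and go through all candidates over $Y$ in it.
For each candidate, run the Euclidean algorithm for up to $N$ calls on each of $(y_1,y_2)$ and $(y_1,y_3)$.
If one of the two runs has not finished, \emph{accept} the candidate and go to Step 4.

Step 4. Apply the algorithm of Theorem \ref{fromseed} to the numbers $x_j,u_s$ of the accepted candidate.

\begin{lem}\label{round}
If the stretch is good, then within $O(n/\log n)$ calls of the start of the round, a positive number not exceeding $\max(v_0/H,H^6)$ is known.
\end{lem}

\begin{proof}
Call such a number \emph{low}.
We follow the round, assuming at each moment that no low number is known yet.

By Lemma \ref{ruler}(a), each replacement in Step 1 divides $v$ by more than $2^{L/2}$.
This cannot happen $2B^4$ times.
So Step 1 ends, after $O(B^7)$ calls, with no window passing.

\smallskip\noindent
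\textbf{Claim 1.} The list of Step 2 lies in $[2^{-44B^6}v,v)$ and has a narrow block.

\smallskip\noindent
\textbf{Proof of Claim 1.}
Let $\lambda_s=\log(r_{i_s}/r_{i_{s+1}})$ and $t=10B$.
Call $s$ \emph{regular} if
\[
s+t<B^3,\qquad\lambda_s\le4BL,\qquad\lambda_s+\dots+\lambda_{s+t}\le4(t+1)BL.
\]
Since $\sum_s\lambda_s\le n=B^4L$, each of the last two conditions excludes at most $B^3/4$ values.
So at least $B^3/4$ values of $s$ are regular.

Let $s$ be regular and $i=i_s$.
Some pair $(i,j)$ with $j\in\{i_{s+1},i_{s+1}+1\}$ does not pass.
For $i_{s+t}\le k<i_{s+t+1}$, \eqref{growth} gives
\[
d_{jk}\geq2^{((t-1)L-3)/2}>2^{4BL}\geq d_{ij}.
\]
By Lemma \ref{ruler}(b), $\max(c_k,c_{k+1})\geq2^{-4(t+1)BL}v\geq2^{-44B^6}v$.
Each regular $s$ thus accounts for $L/8$ selected residues of at least this size, and altogether there are at least $N/32$ of them.
This proves the first assertion.

Selected indices are at least $7$ apart.
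By Lemma \ref{three}, a positive value selected three times would be at most $2H^2$, hence low.
So the list has at least $B^7/64$ members.
They lie in $44B^6$ intervals of the form $[x,2x)$, one of which contains at least $B/2816\geq\lceil C\log n\rceil$ of them.
This proves Claim 1.

\smallskip\noindent
\textbf{Claim 2.} Within $B^7(\log n)^{O(1)}$ calls, Step 3 accepts a candidate, and this candidate satisfies $\gcd(y_1,y_2,y_3)\le2H^2$.

\smallskip\noindent
\textbf{Proof of Claim 2.}
Computing the closures and listing the candidates costs $(\log n)^{O(1)}$ calls per block.
There are two kinds of candidates.

Suppose first that $y_1+y_3\geq5y_2$, so that $y_1>4y_2$.
For $s=2,3$, write $y_1=qy_s+z$ with $z=z_{s,0}$ and $q\geq4$.
By (C3), $z$ divides $(q-1)y_s$.
Hence $z/\gcd(y_s,z)\le q-1$, and the Euclidean algorithm on $(y_1,y_s)$ ends within $O(\log q)$ calls.
By Claim 1 this is $O(B^6)$, which is less than $N$, so the candidate is rejected.
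The cost is $O(\log(\max Y/\min Y))$, where $Y$ is its block.
By Claim 1 again, these logarithms add up to $O(B^6\log n)$ over all blocks.
So all runs on candidates of this kind cost $B^6(\log n)^{O(1)}$ calls.

Suppose next that $y_1+y_3<5y_2$.
Lemma \ref{three} gives $\gcd(y_1,y_2,y_3)\le2H^2$.
If both runs finished, the numbers $g_s=\gcd(y_1,y_s)$ would be known.
They would not be low, so $y_1/g_s<H$.
But
\[
y_1/\gcd(y_1,y_2,y_3)=\operatorname{lcm}(y_1/g_2,\,y_1/g_3),
\]
and then $y_1\le2H^4$ would be low.
So the first candidate of this kind is accepted.
There is such a candidate over any narrow block, by Proposition \ref{narrow}.
This proves Claim 2.

\smallskip\noindent
\textbf{Claim 3.} The numbers $x_j,u_s$ of the accepted candidate form a seed with unit $x_1$, and $g'=\gcd(x_1,u_1,u_2,u_3)\le2H^2$.

\smallskip\noindent
\textbf{Proof of Claim 3.}
By (C1), $g'$ divides every $z_{s,j}$.
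By (C4) it divides $y_1$, and then by (C3) it divides $y_2$ and $y_3$.
So $g'\le2H^2$.
Since $x_1$ is not low, $x_1/g'>H^3$.
Now $x_1/g'$ is the least common multiple of the additive orders of $u_1,u_2,u_3$ modulo $x_1$.
Fix $s$ such that the order of $u_s$ exceeds $H$.

For $2K\le k<j\le3K$, (C2) says that $z_{s,j}-qz_{s,k}=x_{j-k}$, where $q=\lfloor z_{s,j}/z_{s,k}\rfloor$.
We have $0\le q\le H$, because $z_{s,j}<v_0$ and $z_{s,k}$ is not low.
Reducing modulo $x_1$ gives $(1-q)u_s\equiv0$, so $q=1$.
Thus $z_{s,j}-z_{s,k}=x_{j-k}$ for all such $k,j$.
Taking consecutive indices first, we conclude that $x_j=jx_1$ for $1\le j\le K$.
With (C1), this proves Claim 3.

\smallskip
Steps 1 to 3 cost $B^7(\log n)^{O(1)}=O(n/\log n)$ calls.
By Claim 3 and Theorem \ref{fromseed}, Step 4 computes $g'$ with $O(n/\log n)$ further calls, and $g'$ is low.
\end{proof}

\section{The Main Theorem and Its Consequences}

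\subsection{Computing the greatest common divisor}

The master does not know which stretches are good, but it can afford to try a bounded number of them.

\begin{prop}\label{shrink}
Let $n=B^8$, where $B$ is a sufficiently large power of $2$ given to the master.
If $g=\gcd(a,b)$ and $b/g\le2^n$, then a remainder machine can compute a positive number $v\le2^{n/256}g$ with $O(n/\log n)$ calls.
\end{prop}

\begin{proof}
By scaling we may assume $g=1$.
Compute $r_i$ for $i\le4000(N+1)$.
If the sequence reaches $0$, we have the gcd.
Otherwise it consists of $4000$ consecutive stretches, overlapping at their endpoints.
Run a round on each in turn, taking for $v_0$ the least positive number known so far.
Cut each round off when it exceeds the bound of Lemma \ref{round}.

Since $r_0\le H^{2000}$, more than $2000$ of the stretches are good.
Each good stretch either yields a positive number at most $H^6$, or divides the least known positive number by at least $H$.
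The latter cannot happen more than $2000$ times.
So the least positive number known at the end is at most $H^6\le2^{n/256}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First suppose that the master is given $n=B^8\geq\log(b/g)$, with $B\geq2$ a power of $2$.
For bounded $B$ use the Euclidean algorithm.
Otherwise obtain $v$ from Proposition \ref{shrink}, and compute recursively $g_1=\gcd(a,v)$ and then $\gcd(b,g_1)$.
As $g$ divides $v$, the result is $g$.
Both $v/g_1$ and $g_1/g$ are at most $2^{n/256}$, and $n/256=(B/2)^8$.
So the number of calls satisfies
\[
T(n)\le2T(n/256)+O(n/\log n),
\]
whence $T(n)=O(n/\log n)$.

If $n$ is not given, run this procedure for $B=2,4,8,\dots$, cutting each run off at its bound.
A known positive number is a multiple of $g$, so it equals $g$ exactly when it divides both $a$ and $b$.
Thus the master can check each result and halt at the first correct one.
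This happens at the latest when $B^8\geq\log(b/g)$, and the bounds for the successive runs grow geometrically.
\end{proof}

\subsection{Coprimeness and real numbers}

The form of Conjecture \ref{conj} for coprimeness, in which one may also test for equality with $1$, fails as well.

\begin{cor}
Whether $a\geq b\geq4$ are coprime can be decided with $O(\log b/\log\log b)$ calls to the remainder function and zero-tests, and one test for equality with $1$.
\end{cor}

A remainder machine can also be run over the real numbers, with $x\bmod y=x-\lfloor x/y\rfloor y$.
Its computation is invariant under every positive real scaling, so we obtain:

\begin{cor}
If $a,b$ are commensurable positive reals with greatest common measure $g$, then the same machine computes $g$ with $O(n/\log n)$ calls, where $n=2+\log(b/g)$.
\end{cor}

\section{Concluding Remarks}

The machine of Theorem \ref{main} has exactly the primitives of the Euclidean algorithm, and its whole advantage lies in the organization of the calls.
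The result is asymptotic, and the constants are far too large for practical use.

Conjecture \ref{conj} concerns all algorithms and counts their calls, and we have used the freedom that this gives: the master has its own memory and addresses an unbounded number of registers.
We do not know whether the same bound can be attained with finitely many registers, or by a recursive program with no auxiliary storage.

Finally, the worst-case number of calls needed for the gcd now lies between $\Omega(\log\log a)$ and $O(\log a/\log\log a)$.
What is its true order?

\end{document}
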